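# Maximum likelihood kriging is asymptotically efficient for spatially misaligned multivariate air pollution data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pollutants at unmonitored locations are usually predicted by kriging, with a covariance estimated from the same data. We prove that, for multivariate Gaussian fields, the maximum likelihood version of this procedure is asymptotically as good as knowing the true model. Averaged over the location being predicted, the squared Hellinger distance between the fitted and the true conditional distribution is at most $n^{-1+o(1)}$, and no procedure can improve on order $1/n$. The smoothness, range, nugget, cross-covariance and trend may all be unknown, and the covariance model may be nonparametric. The $n$ locations are arbitrary, provided that their spacing is at least a negative power of $n$. The proof rests on a screening inequality for irregular networks. As a consequence, predictive principal components can be found in one step, with nearly the smallest possible reconstruction error.

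## 1 Introduction

The Harvard Six Cities Study gave each participant the pollution level recorded at one central site in his or her city (Dockery et al., 1993). Later cohort studies looked for contrasts within cities and used kriging to predict concentrations where participants lived (Jerrett et al., 2005). Fitting a spatial model at the monitors and passing its predictions to a health model has since become standard practice.

Jandarov et al. (2015) extended this practice to mixtures. They choose principal component loadings whose scores are spatially predictable, and krige each score with an exponential covariance fitted by maximum likelihood. They expect the form of the covariance to matter little. They also ask for a method that finds all components at once and shares information among the scores. Both points lead to one question. If the joint covariance of the pollutants were known, the conditional distribution given the monitors would supply the best prediction of every mixture, and with it the best loadings. How much is lost because the covariance has to be estimated?

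This is a long-standing question in spatial statistics (Stein, 1999, Chapter 6), and it has two main difficulties: (i) in a bounded region, some covariance parameters cannot be estimated consistently (Zhang, 2004), and (ii) real networks mix tight urban clusters with isolated rural sites. The answers we know of assume a fixed working covariance, a known smoothness, a special design or an expanding domain. We review them in Section 6.

In this paper we show that almost nothing is lost. Take $n$ locations and leave out the $i$th. Let $P_i$ be the true conditional distribution of the pollutants there, and let $\hat P_i$ be the distribution reported by universal cokriging after a likelihood fit to the remaining data. Our main result, Theorem 3, states that for every $\epsilon>0$,
$$\frac1n\sum_{i=1}^n E\,h^2(P_i,\hat P_i)\le C_\epsilon\, n^{-1+\epsilon},$$
where $h$ is the Hellinger distance. The constant is uniform over networks with polynomial separation, so infill, increasing-domain and clustered designs are covered together. No parameter has to be identifiable.

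Section 2 describes the data and the covariance models. Section 3 reviews cokriging and gives the proofs. Section 4 shows that the rate and the averaging cannot be improved. Section 5 applies the result to pollutant mixtures, and Section 6 discusses related work and limitations.

## 2 Data

### 2.1 Monitoring data and geographic covariates

We observe $p$ pollutants at distinct locations $s_1,\dots,s_n\in\mathbb R^d$:
$$X_j=Z(s_j)\alpha+w(s_j)+\varepsilon_j .$$
Here $Z(s)$ is a known $p\times q$ matrix of geographic covariates, and $\alpha$ is unknown. The field $w$ is centered, stationary and Gaussian, with
$$\operatorname{Cov}\{w(s),w(s')\}=\int e^{\mathrm i\omega\cdot(s-s')}f(\omega)\,d\omega$$
for a Hermitian $p\times p$ spectral density $f$. The nugget terms $\varepsilon_j\sim N(0,\Psi)$ are independent of one another and of $w$.

Stacking the observations gives $X\sim N(Z\alpha,\Sigma)$. The covariates are arbitrary, except that $Z$ must keep full column rank when any one location is deleted. We write $X_{-i}$ for the data without location $i$, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

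### 2.2 Covariance models

A *model* is any set of pairs $(f,\Psi)$ that satisfy the following conditions with common positive constants $K,\gamma,\eta,K_0,K_1,\dots$.

**(A1)** We have $0\preceq\Psi\preceq KI$ and $f(0)\succeq K^{-1}I$. Whenever $|\omega|\le|\omega'|$,
$$K^{-1}f(\omega')\preceq f(\omega)\preceq K\Big(\frac{1+|\omega'|}{1+|\omega|}\Big)^{\gamma}f(\omega').$$

**(A2)** For every multi-index $\beta$, $\ \|\partial^\beta f(\omega)\|\le K_{|\beta|}(1+|\omega|)^{-d-\eta-|\beta|}$.

Thus the spectrum is smooth, decreases up to constants, and does so at most polynomially. The nugget may be zero or singular. The following are examples.

1. The Matérn family $f(\omega)=\sigma(1+\omega^\top\Phi\omega)^{-\nu-d/2}$, with $\sigma$, $\nu$ and the eigenvalues of $\Phi$ in a compact subset of $(0,\infty)$. The exponential covariance has $\nu=1/2$.
2. Coregionalization models $f=\sum_jA_jf_j$, with any number of such Matérn densities $f_j$, matrices $A_j\succeq0$, and $\sum_jA_j$ bounded above and below. Unknown mixtures of the pollutants may then have different smoothness.
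3. Multivariate Matérn models (Gneiting et al., 2010) with compact parameter sets and uniformly nonsingular coherence matrices.
4. The nonparametric class of all pairs satisfying (A1) and (A2).

Constants $C$ may depend on $d,p,q$, the constants above and any exponents being held fixed. The symbol $n^{o(1)}$ denotes a quantity bounded by $C_\epsilon n^\epsilon$ for every $\epsilon>0$. Neither depends on the locations, the covariates or the true member of the model. Since the loss is bounded, we may assume that $n$ is large.

## 3 Methods

### 3.1 Review of universal cokriging

The conditional law of $X_i$ given $X_{-i}$ is $P_i=N(\mu_i,V_i)$, where $V_i^{-1}$ is the $i$th diagonal block of $\Sigma^{-1}$. For $v\in\mathbb R^p$,
$$v^\top V_iv=\min\{z^\top\Sigma z:\ z=(z_1,\dots,z_n)\in\mathbb R^{np},\ z_i=v\}.\tag{1}$$

Universal cokriging removes $\alpha$ by taking contrasts. Let the columns of $U$ be an orthonormal basis for the orthogonal complement of the columns of $Z$, and put
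$$W=U^\top X,\qquad \Gamma=U^\top\Sigma U,\qquad Q=\Gamma^{-1}.$$
Then $UQU^\top=\Sigma^{-1}-\Pi$, where $\Pi=\Sigma^{-1}Z(Z^\top\Sigma^{-1}Z)^{-1}Z^\top\Sigma^{-1}$.

Let $U_i$ be the $p$ rows of $U$ belonging to location $i$. It has rank $p$ by the condition on $Z$. Write $A_{[i]}=U_iAU_i^\top$. For positive definite $A$,
$$U_i^\top A_{[i]}^{-1}U_i\preceq A^{-1},\tag{2}$$
because multiplying the left side by $A^{1/2}$ on both sides gives an orthogonal projection.

The cokriging error at location $i$ is $e_i=Q_{[i]}^{-1}U_iQW$, and its covariance is $Q_{[i]}^{-1}$ (Dubrule, 1983). The predictive distribution based on $\Sigma$ is therefore
$$P_i^\Sigma=N(X_i-e_i,\ Q_{[i]}^{-1}),$$
which depends on the data only through $X_{-i}$. The restricted likelihood of $X_{-i}$ is the density of the projection of $W$ onto $\ker U_i$. Its quadratic form is
$$Q_{-i}(W)=W^\top QW-e_i^\top Q_{[i]}e_i .\tag{3}$$

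A *likelihood fit* $\hat\Sigma_i$ is any member of the model, chosen measurably from $X_{-i}$, whose log-likelihood is within one of the supremum. Either the restricted likelihood or the ordinary likelihood maximized over $\alpha$ may be used. The plug-in predictive distribution is $\hat P_i=P_i^{\hat\Sigma_i}$.

We measure error by $h^2(P,P')=1-\int\sqrt{dP\,dP'}$, and call the integral the affinity. Two facts follow from the Gaussian integral. First, in dimension $p$ and up to factors depending only on $p$,
$$h^2\{N(0,I),N(u,G^{-1})\}\asymp\min\{1,\ |u|^2+\|G-I\|_F^2\}.\tag{4}$$
Second, two centered Gaussian laws whose covariances have relative eigenvalues $\lambda_j$ have affinity
$$\prod_j\{1-t(\lambda_j)\}^{1/4},\qquad t(\lambda)=\Big(\frac{1-\lambda}{1+\lambda}\Big)^2 .\tag{5}$$

### 3.2 A screening inequality for irregular networks

We call $\Sigma$ *$B$-screened* if
$$\operatorname{diag}(V_1,\dots,V_n)\preceq B\,\Sigma .$$
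Equivalently, the joint covariance matrix of the $n$ standardized leave-one-out errors has largest eigenvalue at most $B$. No single feature of the field can then dominate many of these errors. We prove this property by cutting a linear combination of the data into local pieces whose variances have a controlled sum.

For $c=(c_1,\dots,c_n)\in\mathbb R^{np}$, define $\hat c(\omega)=\sum_jc_je^{-\mathrm i\omega\cdot s_j}$ and $\|c\|_f^2=\int|f^{1/2}\hat c|^2$. Then
$$c^\top\Sigma c=\|c\|_f^2+\sum_jc_j^\top\Psi c_j .$$
Fix a unit vector $\omega_0$. For $0<r\le1$, flatten the spectrum below frequency $1/r$ by setting
$$f_r(\omega)=f\big(\max\{|\omega|,1/r\}\,\omega_0\big),\qquad \|c\|_r^2=\int|f_r^{1/2}\hat c|^2 .$$
For $r\le r'\le 1$, condition (A1) gives
$$f_r\preceq Kf,\quad f\preceq Cf_1,\quad f_{r'}\preceq K(r'/r)^\gamma f_r,\quad f_r(\omega)\preceq K(1+r|\xi|)^\gamma f_r(\omega+\xi).\tag{6}$$

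Fix a smooth function $0\le\varphi\le1$, supported in $\{|x|<1/2\}$, with $\varphi(0)=1$. Given $r$, let $\varphi_yc$ be the vector with blocks $\varphi\{(s_j-y)/r\}c_j$. For a test function $\chi$, define $\check\chi$ by $\chi(x)=\int\check\chi(\xi)e^{-\mathrm i\xi\cdot x}d\xi$.

**Lemma 1.** *If the points of a finite set $Y$ are at least $r$ apart, then $\sum_{y\in Y}\|\varphi_yc\|_r^2\le C\|c\|_r^2$.*

**Proof.** Fix $\omega$ and consider the function
$$F(y)=f_r(\omega)^{1/2}\,\widehat{\varphi_yc}(\omega)=\int e^{\mathrm i\xi\cdot y}\,r^d\check\varphi(r\xi)\,f_r(\omega)^{1/2}\hat c(\omega+\xi)\,d\xi .$$
Sobolev's inequality on the disjoint balls of radius $r/2$ around the points of $Y$ gives
$$\sum_{y\in Y}|F(y)|^2\le Cr^{-d}\sum_{|\beta|\le d}r^{2|\beta|}\int|\partial^\beta F|^2 .$$
By Plancherel's identity and the last inequality in (6), the right side is at most
$$Cr^d\int|\check\varphi(r\xi)|^2(1+r|\xi|)^{2d+\gamma}\,\big|f_r(\omega+\xi)^{1/2}\hat c(\omega+\xi)\big|^2d\xi .$$
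Integrate over $\omega$ and use the rapid decay of $\check\varphi$. ∎

**Lemma 2.** *Suppose that $c_j=0$ for all locations outside a ball of radius $dr$, and that $\sum_jc_js_j^\beta=0$ for all $|\beta|\le\gamma$. Then $\|c\|_f^2\le C\|c\|_r^2$.*

**Proof.** Center the ball at the origin. For $|\omega|\ge1/r$ we have $f\preceq Kf_r$, so consider $0<|\omega|<1/r$. Let $k=\lfloor\gamma\rfloor$, and let $\chi$ be smooth, compactly supported and equal to one on the ball of radius $d$. Put
$$\chi_\omega(x)=\chi(x/r)\Big\{e^{-\mathrm i\omega\cdot x}-\sum_{l\le k}\frac{(-\mathrm i\omega\cdot x)^l}{l!}\Big\}.$$
The moment conditions give
$$\hat c(\omega)=\sum_j\chi_\omega(s_j)c_j=\int\check\chi_\omega(\xi)\hat c(\xi)\,d\xi.$$
As a function of $x/r$, $\chi_\omega$ has bounded support and each of its derivatives is $O\{(r|\omega|)^{k+1}\}$. Hence
$$|\check\chi_\omega(\xi)|\le C(r|\omega|)^{k+1}r^d(1+r|\xi|)^{-d-\gamma}.$$
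By (A1), $f(\omega)\preceq K\{(1+r|\xi|)/(r|\omega|)\}^\gamma f_r(\xi)$. The Cauchy–Schwarz inequality now yields
$$|f(\omega)^{1/2}\hat c(\omega)|^2\le C(r|\omega|)^{2k+2-\gamma}r^d\|c\|_r^2\le Cr^d\|c\|_r^2 .$$
Integrating over $|\omega|<1/r$ finishes the proof. ∎

**Theorem 1.** *Assume (A1), and suppose that the $n\ge2$ locations are at least $\delta$ apart, where $0<\delta\le1/2$. Then $\Sigma$ is $B$-screened with*
$$B=C\log n\,\exp\{C\sqrt{\log(1/\delta)}\}.$$
*Moreover, $\Sigma\succeq C^{-1}\delta^\gamma I$.*

**Proof.** Fix $c$ and a nonempty set $\mathcal I$ of locations. We first show that $c_i^\top V_ic_i$ is small for at least one $i\in\mathcal I$.

Let $\Lambda\ge2$ be an integer, and let $m$ be the least integer with $\sqrt d\,\Lambda^{-m}<\delta$. For $0\le l\le m$, partition $\mathbb R^d$ into nested grids of cubes of side $\Lambda^{-l}$. Let $n_l$ be the number of level-$l$ cubes that meet $\mathcal I$, so that $n_m=|\mathcal I|$.

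Let $D$ be the number of scalar moment conditions in Lemma 2, and put $D_1=2^{d+1}D$. Choose the largest $l\ge1$ for which $n_l>D_1n_{l-1}$, or $l=0$ if there is none. In both cases $n_l\ge D_1^{-m}|\mathcal I|$. Set $r=\Lambda^{-l}$.

Color the level-$l$ cubes by the parities of their coordinates. Select one point of $\mathcal I$ from each occupied cube of the most frequent color. This gives at least $2^{-d}n_l$ points that are at least $r$ apart.

Suppose that $l\ge1$. Within each cube of level $l-1$, divide the selected points into groups of size $D+1$, discarding at most $D$ points. At most $Dn_{l-1}<2^{-d-1}n_l$ points are discarded, so at least $n_l/C$ groups remain. For each group, choose coefficients $\theta_y$ with $\max|\theta_y|=1$ such that
$$z=\sum_y\theta_y\,\varphi_yc$$
satisfies the $D$ moment conditions. Lemma 2 at scale $\Lambda r$, followed by (6), gives
$$\|z\|_f^2\le C\Lambda^\gamma\sum_y\|\varphi_yc\|_r^2,$$
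where the sum is over the group. If $l=0$, let each selected point form its own group, with $z=\varphi_yc$. The same bound then holds because $f\preceq Cf_1$.

The cutoffs have disjoint supports, so the nugget contributions of all the vectors $z$ sum to at most that of $c$. Lemma 1 and $f_r\preceq Kf$ therefore give
$$\sum_{\text{groups}}z^\top\Sigma z\le C\Lambda^\gamma\,c^\top\Sigma c .$$
Each $z$ has $z_i=\pm c_i$ for some $i\in\mathcal I$. Applying (1) to the $z$ of smallest variance,
$$\min_{i\in\mathcal I}c_i^\top V_ic_i\le\frac{C\Lambda^\gamma D_1^{m}}{|\mathcal I|}\,c^\top\Sigma c .$$

Now let $\mathcal I$ index the $j$ largest values of $c_i^\top V_ic_i$, and sum over $j=1,\dots,n$. This shows that $\Sigma$ is screened with constant $C\Lambda^\gamma D_1^m\log n$. Taking $\log\Lambda\asymp\sqrt{\log(1/\delta)}$ proves the first claim.

For the second, apply Lemma 1 with $r=\delta$ and $Y=\{s_1,\dots,s_n\}$. The vector $\varphi_{s_j}c$ has the single block $c_j$, and $f_\delta\succeq C^{-1}\delta^\gamma I$ on the unit ball. Thus $\delta^\gamma|c|^2\le C\|c\|_\delta^2\le Cc^\top\Sigma c$. ∎

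### 3.3 Comparison of two covariance matrices

From now on $\Sigma$ is the true covariance. We first show that the unknown trend costs little.

**Lemma 3.** *If $\Sigma$ is $B$-screened and $B'=2(q+1)B$, then*
$$\sum_iU_i^\top Q_{[i]}^{-1}U_i\preceq B'Q^{-1}\tag{7}$$
*and $\sum_iE\,h^2(P_i,P_i^\Sigma)\le CB$.*

**Proof.** Put $\ell_i=\operatorname{tr}(V_i\Pi_{ii})$. Then $\sum_i\ell_i\le B\operatorname{tr}(\Sigma\Pi)=Bq$.

If $\ell_i\le1/2$, then $Q_{[i]}=V_i^{-1}-\Pi_{ii}\succeq V_i^{-1}/2$. These locations contribute at most $2B\,U^\top\Sigma U=2BQ^{-1}$ to (7). There are at most $2Bq$ other locations, and each contributes at most $Q^{-1}$ by (2). This proves (7).

The difference between the two predictors is centered and independent of $X_i-\mu_i$, so its covariance is $Q_{[i]}^{-1}-V_i$. When $\ell_i\le1/2$, (4) gives $E\,h^2(P_i,P_i^\Sigma)\le C\ell_i$. Otherwise $h^2\le1\le2\ell_i$. ∎

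Let $\Sigma'$ be a second covariance matrix, with corresponding quantities $\Gamma',Q',e_i'$. Define
$$R=(Q-Q')(Q+Q')^{-1}(Q-Q')=Q+Q'-4(\Gamma+\Gamma')^{-1}\tag{8}$$
and
$$\rho_i=\operatorname{tr}\big(Q_{[i]}^{-1}R_{[i]}\big),\qquad T=\operatorname{tr}\{(Q+Q')^{-1}R\}=\sum_jt(\lambda_j),$$
where the $\lambda_j$ are the eigenvalues of $\Gamma^{-1}\Gamma'$. Both identities follow by simultaneous diagonalization. The number $T$ measures how easily the two covariances can be told apart, and $\rho_i$ measures their disagreement at location $i$.

**Lemma 4.** *If $\Sigma$ and $\Sigma'$ are $B$-screened, then $\sum_i\min(1,\rho_i)\le9B'T$.*

**Proof.** Since a matrix and its transpose have the same norm, (7) is equivalent to
$$UQU^\top\preceq B'\operatorname{diag}(Q_{[1]},\dots,Q_{[n]}).$$
This inequality is linear in $Q$, so (7) also holds for $S=Q+Q'$. Hence the numbers $\rho_i^\circ=\operatorname{tr}(S_{[i]}^{-1}R_{[i]})$ satisfy
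$$\sum_i\rho_i^\circ\le B'\operatorname{tr}(S^{-1}R)=B'T.$$

Fix $i$ and replace $U_i$ by $Q_{[i]}^{-1/2}U_i$. This leaves $\rho_i$ and $\rho_i^\circ$ unchanged and makes $Q_{[i]}=I$. Put $G=Q'_{[i]}$. By (2) applied to $S$,
$$R_{[i]}\succeq(I-G)(I+G)^{-1}(I-G).\tag{9}$$
Thus $t(g)\le\rho_i^\circ$ for every eigenvalue $g$ of $G$. If $\rho_i^\circ\le1/9$, then $G\preceq2I$ and $\rho_i\le3\rho_i^\circ$. In all cases $\min(1,\rho_i)\le9\rho_i^\circ$. ∎

**Lemma 5.** *Fix $i$ and $H\ge1$. Let $\mathcal E$ be the event that the restricted likelihood of $X_{-i}$ at $\Sigma'$ is at least $e^{-H}$ times its value at $\Sigma$.*

*(a) If $T>16H+2p$, then $\Pr(\mathcal E)\le e^{-3H}$.*

*(b) In every case, $\Pr\{\mathcal E\text{ and }h^2(P_i^\Sigma,P_i^{\Sigma'})>CH\rho_i\}\le Ce^{-3H}$.*

**Proof.** Let $\mathcal A\le1$ be the affinity of the two restricted likelihoods. Their normalized geometric mean is a centered Gaussian law $\tilde P$ with quadratic form $(Q_{-i}+Q'_{-i})/2$. For any event $\mathcal F$ determined by the contrasts of $X_{-i}$,
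$$\Pr(\mathcal E\cap\mathcal F)\le e^{H/2}\mathcal A\,\tilde P(\mathcal F).\tag{10}$$

(a) Restricting $\Gamma$ and $\Gamma'$ to $\ker U_i$, which has codimension $p$, gives relative eigenvalues that interlace the $\lambda_j$. The function $t$ is the sum of an increasing and a decreasing function, each with values in $[0,1]$. The restriction therefore lowers $\sum_jt(\lambda_j)$ by at most $2p$. By (5), $\mathcal A\le e^{-(T-2p)/4}\le e^{-4H}$, and (10) applies.

(b) The claim is trivial if $\rho_i>1/6$. Otherwise, normalize $Q_{[i]}=I$ as before. Inequality (9) gives $I/2\preceq G\preceq2I$ and $\|G-I\|_F^2\le3\rho_i$.

The standardized difference between the two predictions is $u=e_i-e_i'$. It is linear in $W$. Like $Q_{-i}$ and $Q'_{-i}$, it is unchanged when a vector in the range of $U_i^\top$ is added to $W$. To compare these three quantities, we may therefore assume that $e_i=0$. Then $Gu=U_i(Q-Q')W$, and (3) gives
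$$|Gu|^2\le\rho_i\,W^\top(Q+Q')W=\rho_i\{Q_{-i}(W)+Q'_{-i}(W)+u^\top Gu\}.$$
Since $u^\top Gu\le2|Gu|^2$ and $|u|\le2|Gu|$, it follows that
$$|u|^2\le6\rho_i\{Q_{-i}(W)+Q'_{-i}(W)\}\quad\text{for all }W.$$
Under $\tilde P$, the $p$-vector $u$ thus has covariance at most $12\rho_iI$. Consequently
$$\tilde P(|u|^2>192H\rho_i)\le\Pr(\chi_p^2>16H)\le2^{p/2}e^{-4H}.$$
Combine this with (4) and (10). ∎

### 3.4 Uniformity over the model

Lemma 4 concerns a single $\Sigma'$, whereas the fit changes with the omitted location and with the data. We need to take a maximum over $\Sigma'$ inside the sum. To do so, we show that a few of the matrices $R$ dominate all the others.

Call a family of symmetric matrices *thin* if its norms are polynomially bounded in $n$ and, for each fixed $b$, its members all lie within $n^{-b}$ of a linear space of dimension $n^{o(1)}$. Sums of thin families are thin. Congruence by a fixed matrix of polynomially bounded norm also preserves thinness.

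**Lemma 6.** *For each fixed $b$, a finite thin family has $k=n^{o(1)}$ members $A_1,\dots,A_k$ such that every member is within $n^{-b}$ of some $\sum_j\theta_jA_j$ with all $|\theta_j|\le1$.*

**Proof.** Approximate every member within $n^{-b-1}$ in a space of dimension $n^{o(1)}$. Among the approximations, choose a basis for their span that has maximal volume. By Cramer's rule, every approximation has coefficients in $[-1,1]$ in this basis. Returning to the original matrices costs at most $(k+1)n^{-b-1}$. ∎

**Lemma 7.** *Let $\mathcal C$ be a finite thin family of covariance matrices $\Sigma'$ with $T\le H_1=n^{o(1)}$. Suppose that these matrices and $\Sigma$ have eigenvalues in $[n^{-a},n^a]$ for a fixed $a$. Then the corresponding matrices $R$ form a thin family.*

**Proof.** By (8), it suffices to treat the inverses of $\Gamma'$ and of $(\Gamma+\Gamma')/2$. The second family satisfies the same hypotheses, because its relative eigenvalues $(1+\lambda_j)/2$ lie between $1$ and $\lambda_j$. So it is enough to show that the matrices $(I+E)^{-1}$ form a thin family, where $E=\Gamma^{-1/2}\Gamma'\Gamma^{-1/2}-I$.

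Fix $b$ and $\epsilon>0$, and apply Lemma 6 to the matrices $E$ with a sufficiently large exponent. Then each $(I+E)^{-1}$ is within $n^{-b}/2$ of some $A^{-1}$, where
$$A=I+\sum_{j\le k}\theta_jE_j,\qquad|\theta_j|\le1,\qquad k=n^{o(1)}.$$

Put $\tau=n^{-\epsilon}/(k+1)$. Since $t(\lambda)\ge\tau^2/9$ when $|\lambda-1|>\tau$, each $E_j$ has at most $9H_1/\tau^2$ eigenvalues outside $[-\tau,\tau]$. Split its spectral decomposition as $E_j=F_j+L_j$, where $\|F_j\|\le\tau$ and $\operatorname{rank}L_j\le9H_1/\tau^2$. The ranges of all the $L_j$ span a space $\mathcal B$ of dimension at most $n^{2\epsilon+o(1)}$.

Write $F=\sum_j\theta_jF_j$, $L=\sum_j\theta_jL_j$ and $M=(I+F)^{-1}$. Two applications of the resolvent identity give
$$A^{-1}=M-M(L-LA^{-1}L)M .$$
The middle factor has polynomially bounded norm, and its row and column spaces lie in $\mathcal B$. Since $\|F\|\le n^{-\epsilon}$, we can replace $M$ by $\sum_{l\le J}(-F)^l$ at a cost of at most $n^{-b}/2$, where $J$ depends only on $a,b,\epsilon$.

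This truncated series lies in the span of the products of at most $J$ of the $F_j$. The resulting approximations therefore lie in one linear space, of dimension at most
$$(k+1)^{2J}\{1+(\dim\mathcal B)^2\}\le n^{4\epsilon+o(1)}.$$
As $\epsilon$ is arbitrary, the family is thin. ∎

### 3.5 Efficiency of maximum likelihood kriging

**Theorem 2.** *Let $\mathcal S$ be a thin family of $B$-screened covariance matrices with eigenvalues in $[n^{-a},n^a]$ for a fixed $a$. If $\Sigma\in\mathcal S$, then likelihood fits over $\mathcal S$ satisfy*
$$\sum_{i=1}^nE\,h^2(P_i,\hat P_i)\le B\,n^{o(1)}.$$

**Proof.** We first reduce to a finite family. Up to an additive constant, the profile and restricted log-likelihoods differ by half the log-determinant of a $q\times q$ Schur complement whose eigenvalues lie in $[n^{-a},n^a]$. For either kind of fit, the restricted log-likelihood at $\hat\Sigma_i$ is therefore at least its value at $\Sigma$ minus $1+qa\log n$.

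With probability at least $1-C/n$, we have $|W|\le n^{a+2}$. Normalize $Q_{[i]}=I$, so that $\|U_i\|^2\le n^a$ and $n^{-2a}I\preceq Q'_{[i]}\preceq n^{2a}I$. On this event, the restricted log-likelihood, $e_i'$ and $Q'_{[i]}$ are Lipschitz functions of $\Sigma'$ with polynomially bounded constants.

Take an $n^{-b}$-net $\mathcal N\subset\mathcal S$, with $b$ fixed and large. By thinness and a volume bound, we can arrange that $\log|\mathcal N|=n^{o(1)}$. Put $H=\log|\mathcal N|+\log^2n$. On the event above, the net point $\Sigma'$ nearest to $\hat\Sigma_i$ satisfies $h(P_i^{\Sigma'},\hat P_i)\le1/n$, and its event $\mathcal E$ from Lemma 5 occurs.

Define the nonrandom set
$$\mathcal C=\{\Sigma'\in\mathcal N:\ T\le16H+2p\},$$
which does not depend on $i$. Apply Lemma 5 to every member of $\mathcal N$. The union of the exceptional events has probability at most $Ce^{-2H}\le C/n$. The triangle inequality gives
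$$E\,h^2(P_i,\hat P_i)\le3E\,h^2(P_i,P_i^\Sigma)+CH\max_{\Sigma'\in\mathcal C}\min\{1,\rho_i(\Sigma')\}+\frac Cn .\tag{11}$$

The matrices $R$ are positive semidefinite. By Lemmas 6 and 7, there are $\Sigma_1,\dots,\Sigma_k\in\mathcal C$, with $k=n^{o(1)}$, such that
$$R(\Sigma')\preceq\sum_{j\le k}R(\Sigma_j)+n^{-a-1}I\qquad\text{for all }\Sigma'\in\mathcal C.$$
Since $I\preceq n^aQ$, this implies $\rho_i(\Sigma')\le\sum_j\rho_i(\Sigma_j)+p/n$. Lemma 4 now gives
$$\sum_i\max_{\Sigma'\in\mathcal C}\min\{1,\rho_i(\Sigma')\}\le9kB'(16H+2p)+p .$$
Sum (11) over $i$, and bound its first term by Lemma 3. ∎

We can now state the main result.

**Theorem 3.** *Let the model satisfy (A1) and (A2) and contain the true covariance. For all $\kappa,\epsilon>0$ there is a constant $C$ with the following property. For every $n\ge2$ and every set of $n$ locations at least $n^{-\kappa}$ apart, likelihood fits satisfy*
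$$\frac1n\sum_{i=1}^nE\,h^2(P_i,\hat P_i)\le C\,n^{-1+\epsilon}.$$

**Proof.** Theorem 1 gives $B=n^{o(1)}$ and a polynomial lower bound on the eigenvalues. The variances are bounded, so the eigenvalues are at most $Cn$. It remains to check thinness.

Divide frequency space into $[-1,1]^d$ and the shells $2^{j-1}<|\omega|_\infty\le2^j$. For $0\le j\le J$, divide the $j$th region into cubes of side $2^j/M$, where $M$ is an even integer. On each cube, replace $f$ by a Taylor polynomial of degree $l-1$. Beyond the last shell, replace it by zero. By (A2), the $L^1$ error is at most
$$C_lM^{-l}+C2^{-\eta J}.$$
The approximations lie in a linear space of dimension at most $C_lJM^d$.

Given $\epsilon'>0$, take $M\asymp n^{\epsilon'}$. Choosing $l$ large and $J$ a large multiple of $\log n$ makes the error smaller than any prescribed negative power of $n$. The map $(f,\Psi)\mapsto\Sigma$ is linear, and an $L^1$ error in $f$ changes $\Sigma$ by at most $Cn$ times as much in norm. The nugget adds at most $p^2$ dimensions. Hence the family is thin, and Theorem 2 applies. ∎

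Theorem 2 also covers nonstationary models with a nugget. If $\Sigma\succeq K^{-1}I$ and its diagonal blocks are at most $KI$, then it is $K^2$-screened. Suppose in addition that its entries are smooth functions of a parameter in a cube of fixed dimension, with uniform bounds on the derivatives of each order. Piecewise polynomial approximation in the parameter then gives thinness. In this case no separation of the locations is needed.

## 4 Sharpness of the results

The examples below use the two-point argument. If two laws of the data have affinity bounded away from zero, no procedure can be much closer to both of the corresponding targets than these targets are to each other.

### 4.1 The rate

Suppose that the model contains $\Sigma$ and $(1+n^{-1/2})\Sigma$. By (5), the two laws of $X_{-i}$ have affinity bounded below. By (4), the two versions of $P_i$ are at Hellinger distance of order $n^{-1/2}$. So for every network and every procedure, the average loss is at least $1/(Cn)$ under one of these covariances. The exponent $-1$ in Theorem 3 is therefore optimal.

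### 4.2 The average over locations

Let $p=d=1$ and take the covariance $e^{-|s-s'|}$, with nugget either $0$ or $1/n$. Put $s_j=j$ for $j<n$ and $s_n=1+n^{-2}$.

The two covariances of $X_{-n}$ have relative eigenvalues $1+O(1/n)$, so the affinity tends to one. However, $V_n\le2n^{-2}$ in the first case and $V_n\ge1/n$ in the second. No procedure has vanishing loss at $s_n$ under both. Thus the average in Theorem 3 cannot be replaced by a maximum.

### 4.3 The screening condition

Let $p=1$ and $\Sigma=I-(1-u)\mathbf 1\mathbf 1^\top/n$, with $u\in\{n^{-2},n^{-3}\}$. This family is thin and polynomially conditioned.

The two covariances of $X_{-i}$ differ only in the eigenvalue $\{1+(n-1)u\}/n$, so the affinity again tends to one. But $V_i\sim nu$ for every $i$. Every procedure therefore has average loss bounded away from zero under one of the two. A small model is not enough without screening.

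## 5 Application to multi-pollutant exposure

### 5.1 Prediction at subject locations

Suppose that $n$ monitors are drawn independently from a distribution $\pi$, which may depend on $n$. Assume that
$$\Pr(|s_1-s_2|\le u)\le Ku^{1/K}\quad\text{for all }u>0.$$
This allows any bounded density, and also monitors placed along roads. Let a subject's location be drawn independently from a distribution bounded by $K\pi$.

We assume that all locations are independent of the field, that the monitors' covariate matrix has full column rank almost surely, and that the fit ignores the labels of the monitors. Let $P=N(\mu,V)$ be the true conditional distribution of the subject's exposure, and let $\hat P=N(\hat\mu,\hat V)$ be the fitted one.

**Corollary 1.** *For a model as in Theorem 3, $E\,h^2(P,\hat P)\le Cn^{-1+\epsilon}$.*

**Proof.** At the cost of a fact $K$, we may draw the subject from $\pi$. The $n+1$ locations are then exchangeable. They are at least $(n+1)^{-3K}$ apart except with probability $C/n$. Apply Theorem 3 conditionally on them. ∎

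Given the monitoring data, the mean squared error of a predicted score $v^\top\hat\mu$ is $v^\top Vv+\{v^\top(\hat\mu-\mu)\}^2$. No predictor has error below $v^\top Vv$. By (4) and Markov's inequality,
$$\sup_{v\ne0}\frac{\operatorname{MSE}(v^\top\hat\mu)}{v^\top Vv}=1+O_P(n^{-1+\epsilon}),\qquad
\sup_{v\ne0}\Big|\frac{v^\top\hat Vv}{v^\top Vv}-1\Big|=O_P(n^{-1/2+\epsilon}).$$
One fit thus gives efficient predictions and asymptotically correct variances for all mixtures at once, including mixtures chosen from the monitoring data.

The same fit serves nonlinear health models. For any exposure–response function with $|g|\le1$,
$$\Big|\int g\,d\hat P-\int g\,dP\Big|\le2\sqrt2\,h(P,\hat P).$$
The conditional expectations needed for regression calibration are therefore estimated with root mean squared error $O(n^{-1/2+\epsilon})$, uniformly in $g$.

### 5.2 Predictive principal components in one step

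Consider any number $N$ of subjects located as above, and assume that $|Z(s)\alpha|\le K$. Let $\mathbf X$ be their $N\times p$ matrix of exposures. Jandarov et al. (2015) tune their method by the Frobenius error of reconstructing the pollutants from predicted scores. Its population version, for a reconstruction $M$, is
$$\mathcal R(M)=\big(N^{-1}E\|\mathbf X-M\|_F^2\big)^{1/2}.$$

Let $\mathcal M$ be any nonempty closed set of $N\times p$ matrices, such as the matrices of rank at most $k$. We propose the following procedure.

1. Fit the joint covariance by maximum likelihood.
2. Form the matrix $\hat{\mathbf X}$ of cokriging predictions, truncated entrywise to $[-\log n,\log n]$.
3. Let $\hat M$ be a nearest point of $\mathcal M$ to $\hat{\mathbf X}$ in Frobenius norm.

For the rank constraint, the last step is a single singular value decomposition. Sparsity of the loadings can be imposed through the choice of $\mathcal M$.

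**Corollary 2.** *Let $M\in\mathcal M$ be any competing reconstruction computed from the monitoring data and the locations, possibly using the true covariance and trend. Then*
$$\mathcal R(\hat M)\le\mathcal R(M)+Cn^{-1/2+\epsilon}.$$

**Proof.** Let $\bar{\mathbf X}$ be the matrix of true conditional means. Given the locations, its entries are Gaussian with bounded means and variances. Truncating them costs $O(1/n)$ in mean square. Since $V$ is bounded, (4) shows that a truncated row differs from the corresponding row of $\hat{\mathbf X}$ by at most $Ch(P,\hat P)\log n$. Corollary 1 therefore gives
$$N^{-1}E\|\hat{\mathbf X}-\bar{\mathbf X}\|_F^2\le Cn^{-1+2\epsilon}.$$
By the choice of $\hat M$,
$$\|\bar{\mathbf X}-\hat M\|_F\le\|\bar{\mathbf X}-M\|_F+2\|\hat{\mathbf X}-\bar{\mathbf X}\|_F .$$
Finally, $\mathcal R(M)^2=\mathcal R(\bar{\mathbf X})^2+N^{-1}E\|\bar{\mathbf X}-M\|_F^2$, and likewise for $\hat M$. Minkowski's inequality completes the proof. ∎

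## 6 Discussion

We have shown that estimating the covariance costs at most $n^{-1+o(1)}$ in average predictive loss. This holds even for the nonparametric class of Section 2.2. In principle, then, an analysis need not depend on the exponential form being adequate.

The closest earlier work concerns the efficiency of kriging under a wrong or estimated covariance. Stein (1988) proved asymptotic efficiency for a fixed working covariance whose Gaussian measure is equivalent to the true one. Kirchner and Bolin (2022) gave necessary and sufficient conditions for uniform asymptotic optimality of a fixed working covariance. Putter and Young (2001) treated estimated covariances under a contiguity condition. Kaufman and Shaby (2013) and Li (2022) studied Matérn fields of known smoothness, Petit (2022) allowed unknown smoothness on an equally spaced circle, and Bachoc (2014) studied parametric models on expanding perturbed grids. We know of no earlier efficiency theorem for likelihood-based kriging that allows unknown smoothness and nugget on general networks, even for one pollutant.

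Screening has been studied as a limit property by Stein (2002, 2011). Schäfer et al. (2021) proved exponential screening for elliptic Green's functions at homogeneously spread points. Theorem 1 asserts a weaker, aggregate property, but it holds for clustered designs and matrix-valued spectra.

Several ingredients of the proof are borrowed. Lemmas 1 and 2 adapt the localization and vanishing-moment arguments of function space theory (Triebel, 1992). The square-root likelihood ratio in Lemma 5 is a standard device (Wong and Shen, 1995). Lemma 6 is Auerbach's maximal-volume argument, also known as a barycentric spanner (Awerbuch and Kleinberg, 2008). Entropy bounds such as those of Yang and Barron (1999) control the predictive error of mixtures summed over sample sizes. Section 4.3 shows why they do not settle the problem at a given sample size.

In the applied literature, Tho et al. (2023) use cokriging before regression with misaligned covariates, and Chen et al. (2026) examine when joint kriging improves on separate kriging. Szpiro and Paciorek (2013) treat the exposure surface as fixed and allow a misspecified exposure model. Our results instead require a Gaussian field whose covariance belongs to the model, with locations chosen independently of it.

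The constants are not explicit, the number of pollutants is fixed, and we give no algorithm for maximizing the nonparametric likelihood. It remains open whether the factor $n^\epsilon$ can be removed for parametric models, and whether Theorem 1 holds with a constant that does not depend on the network.
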